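\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{thm}{\sc theorem}[section]
\newtheorem{lemma}[thm]{\sc lemma}
\newtheorem{prop}[thm]{\sc proposition}
\newtheorem{cor}[thm]{\sc corollary}
\newenvironment{pf}{\noindent\emph{Proof.}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}

\begin{document}

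\title{Twisted homology of quantum semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\centerline{MSC (2020): 16E40, 17B37, 19D55, 58B34}

\begin{abstract}
We determine the twisted Hochschild and cyclic homology of the quantized
coordinate algebra of any simply connected semisimple group $G$, in all
degrees, for every $q$ that is not a root of unity and every twisting
automorphism coming from left and right translation by the maximal torus.
Each weight space is finite-dimensional and is computed by an explicit
bounded complex, built from Rouquier complexes, in which $q$ does not appear.
Closed formulas follow for the untwisted theory, the top degree and periodic
cyclic homology. The $\Ext$ groups between the Verma modules of the classical
principal block all occur in the answer.
\end{abstract}

\section{Introduction}

Hochschild and cyclic homology stand in for differential forms and de Rham
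cohomology in noncommutative geometry. For quantum groups they were first
computed by Masuda, Nakagami and Watanabe \cite{MNW}, who treated $SL(2)$, and
by Feng and Tsygan \cite{FT}, who treated the formal quantization of any
semisimple group $G$. In both cases the Hochschild homology stops at the rank
of $G$, well below its dimension.

Kustermans, Murphy and Tuset \cite{KMT} introduced variants $HH^\s_*$ and
$HC^\s_*$ that depend on an automorphism $\s$. Hadfield and Kr\"ahmer
\cite{HK1} computed them for quantum $SL(2)$ and all $\s$ that rescale the
generators, and found that suitable $\s$ remove the dimension drop. The
calculation was completed, and some dimensions corrected, in \cite{HK2}. In
higher rank there is Poincar\'e duality \cite{HK3,BZ}, which reduces the top
degree to a question about normal elements. For $SL(N)$ the first Hochschild
cohomology \cite{LL} and the homology with certain one-dimensional
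coefficients \cite{KS} are also known. We know of no calculation of the
twisted theory in all degrees for a simple group of rank greater than one.

In this paper we carry out that calculation for all $G$. Let $G$ be a simply
connected complex semisimple group of rank $r\ge1$, with maximal torus $T$,
Cartan subalgebra $\fh$, Weyl group $W$, roots $\Phi\supset\Phi^+$, root
lattice $Q$ and weight lattice $P$. Let $q\in\bC^\times$ not be a root of
unity, and fix a logarithm of $q$. Short roots have $(\al,\al)=2$. We put
$q_\al=q^{(\al,\al)/2}$, and define $q^\mu\in T$ by
$\nu(q^\mu)=q^{(\mu,\nu)}$. The quantized coordinate algebra
$\A=\A(G_q)=\bigoplus\A_{\mu,\nu}$ is graded by $P\times P$. For $s,t\in T$ let
$$\s=\s_{s,t},\qquad \s|_{\A_{\mu,\nu}}=\mu(s)^{-1}\nu(t).$$
For $SL(2)$ these are exactly the automorphisms in the main theorem of
\cite{HK1}. The groups $HH^\s_n(\A)$ and $HC^\s_n(\A)$ inherit the grading.

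For $p\in T$ let $\Phi_p$ be the set of roots with
$\al(p)=q_\al^{2n_\al(p)}$ for some $n_\al(p)\in\bZ$. It is a root system and
depends only on the coset $pq^{2P}$. Call $p$ \emph{antidominant} if
$n_\al(p)\le0$ for all $\al\in\Phi_p^+=\Phi_p\cap\Phi^+$. Given $(\nu,t)$, put
$\Phi'=\Phi_{tq^\nu}$, let $W'$ be its Weyl group, and write
\begin{equation}\label{target}
tq^{\nu}=x'b,\qquad tq^{-\nu}=y'c
\end{equation}
with $x',y'\in W'$ and $b,c$ antidominant. We say that $(\mu,s)$ is
\emph{linked} to $(\nu,t)$ if there are $w\in W$ and $x,y\in W'$ with
\begin{equation}\label{source}
w(sq^{\mu})=xb,\qquad w(sq^{-\mu})=yc .
\end{equation}
In that case we can and do choose $w$ so that $w^{-1}\Phi'^+\subset\Phi^+$.

Let $R=\bC[[\fh]]$, with maximal ideal $\fm$, and let $R^b,R^c$ be the
invariants of the stabilizers $W_b,W_c$. For a simple root $\al$ of $\Phi'$
put $B_\al=R\otimes_{R^{s_\al}}R$ and
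$$F_\al=(R\xrightarrow{\ \eta_\al\ }B_\al),\qquad
\eta_\al(1)=\tfrac12(\al\otimes1+1\otimes\al),$$
in degrees $-1,0$. For $x\in W'$ the Rouquier complex $F_x$ is the tensor
product over $R$ of the $F_\al$ along a reduced word for $x$. Let
$K=R\otimes\bigwedge\fh^*$ be the Koszul resolution of $R/\fm$. Writing
$\otimes_R$ as juxtaposition, set
$$C(x,y)=F_{x^{-1}}KF_y,\qquad
D^\bullet=\Hom^\bullet_{R^b\text{-}R^c}\bigl(C(x,y),C(x',y')\bigr).$$
The complexes $C(x,y)$ carry an explicit operator $h$ of degree $-1$, given in
(\ref{defh}).

\begin{thm}\label{main}
Let $\s=\s_{s,t}$. If $(\mu,s)$ is not linked to $(\nu,t)$, then
$HH^\s_*(\A)_{\mu,\nu}$ and $HC^\s_*(\A)_{\mu,\nu}$ vanish. If it is linked,
then for every $n$ they are finite-dimensional, and
\begin{align*}
\dim HH^\s_n(\A)_{\mu,\nu}&=\dim H^n\bigl(D^\bullet,\,[d,-]\bigr),\\
\dim HC^\s_n(\A)_{\mu,\nu}&=\dim H^n\bigl(D^\bullet[[u]],\,[d+uh,-]\bigr),
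\qquad \deg u=2.
\end{align*}
\end{thm}

In many cases the right hand sides can be evaluated. Let $w_0$ be the longest
element of $W$, let $\al_i$ be the simple roots, and let $\rho$ be half the
sum of the positive roots.

\begin{thm}\label{closed}
Let $\s=\s_{s,t}$.
\begin{enumerate}
\item Suppose that neither $\al(s)$ nor $\al(t)$ is a nonzero integer power of
$q_\al$, for any root $\al$. This includes $\s=\mathrm{id}$. Then
$$\dim HH^\s_n(\A)_{\mu,\nu}=
\begin{cases}\binom rn&(\nu,t)\in W(\mu,s),\\0&\text{otherwise.}\end{cases}$$
\item $HH^\s_n(\A)=0$ for $n>\dim G$. Moreover $HH^\s_{\dim G}(\A)\neq0$ if
and only if $s=w_0t$ and $t=zq^{-2\rho-\lambda}$ with $z$ central in $G$ and
$\lambda\in P^+$. Its dimension is then
$\prod_i(\langle\lambda,\al_i^\vee\rangle+1)$.
\item If $(\mu,\nu)\ne(0,0)$, then
$\dim HC^\s_n(\A)_{\mu,\nu}=\sum_{j\ge0}(-1)^j\dim HH^\s_{n-j}(\A)_{\mu,\nu}$.
For $n\ge\dim G$, and hence for periodic cyclic homology,
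$$\dim HC^\s_n(\A)=
\begin{cases}2^{r-1}&t\in Ws,\\0&\text{otherwise.}\end{cases}$$
\item For $x,x'\in W$ take $(\mu,s)=(\rho-x\rho,\,q^{-\rho-x\rho})$ and
$(\nu,t)=(\rho-x'\rho,\,q^{-\rho-x'\rho})$. Then
$$\dim HH^\s_n(\A)_{\mu,\nu}=\sum_j\binom rj
\dim\Ext^{n-j}_{\cO}\bigl(\Delta(x\cdot0),\Delta(x'\cdot0)\bigr),$$
where $\Delta$ denotes Verma modules in the classical category $\cO$ of
$\mathrm{Lie}\,G$.
\end{enumerate}
\end{thm}

For $\s=\mathrm{id}$, part 1 is a counterpart for numerical $q$ of the
calculation in \cite{FT}. Part 2 extends the $SL(2)$ result of \cite{HK1}; it
can also be approached through \cite{BZ} and the normal elements of $\A$
\cite{Jo}. Part 4 explains the form of Theorem~\ref{main}: a closed formula
for all $\s$ would determine the extensions between Verma modules, which is a
long-standing open problem (see \cite{Ma}).

The method of \cite{HK1} is a Koszul resolution of the counit. We instead
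identify $HH^\s_n(\A)_{\mu,\nu}^*$ with an $\Ext$ group between two principal
series representations of the Drinfeld double, and resolve these. The first
step develops the Hopf algebra reduction of \cite{FT}, using free
Yetter--Drinfeld modules as in Bichon \cite{Bi} and a cyclic operator of the
kind found in \cite{HKRS}. The link between principal series and Verma modules
is due to Joseph and Letzter \cite{Jo,VY}. The passage to $R$-bimodules
follows Bernstein--Gelfand \cite{BG}, Soergel \cite{So1,So2} and Fiebig
\cite{Fi}. Quantum versions of Soergel's theory have been given for blocks of
category $\cO$ by Futorny and Liu \cite{FL}, and for Harish-Chandra bimodules
at roots of unity by Vu \cite{Vu}. We need a version for bimodules with
arbitrary central characters at any $q$ that is not a root of unity, and we
prove it here. The operator $h$ comes from the work of Gorsky and Hogancamp
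\cite{GH} on link homology.

Section~\ref{s2} recalls the twisted theory and expresses it through
Yetter--Drinfeld modules. Section~\ref{s3} rewrites these in terms of
bimodules over the quantized enveloping algebra. Section~\ref{s4} resolves the
principal series and makes the comparison with $R$-bimodules.
Theorem~\ref{main} is proved in section~\ref{s5}. Theorem~\ref{closed} is
proved in section~\ref{s6}, where we also compare with the known results for
$SL(2)$.

\section{Twisted homology and Yetter--Drinfeld modules}\label{s2}

\subsection{\sc notation}

Let $U$ be the quantized enveloping algebra with generators $e_i,f_i,k_\nu$
($\nu\in P$) and coproduct
$$\Delta(e_i)=e_i\otimes1+k_{\al_i}\otimes e_i,\qquad
\Delta(f_i)=f_i\otimes k_{-\al_i}+1\otimes f_i .$$
The letters $V,V'$ denote finite-dimensional $U$-modules of type 1, and
$V(\lambda)$ is the simple one of highest weight $\lambda$. Their matrix
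coefficients form the Hopf algebra $\A$, whose right comodules are the direct
sums of such modules. The coefficients of $\phi\in(V_\mu)^*$ and $v\in V_\nu$
span $\A_{\mu,\nu}$. We write $a_1\otimes a_2$ for coproducts and
$m_0\otimes m_1$ for coactions.

Each $t\in T$ is a character of $\A$, equal to $\nu(t)\varepsilon$ on
$\A_{\mu,\nu}$, and $\s_{s,t}(a)=s^{-1}(a_1)a_2t(a_3)$. With $g=q^{2\rho}$ we
have $S^2=\s_{g,g}$.

\subsection{\sc the twisted complex}

The spaces $\A^{\otimes(n+1)}$ form a paracyclic module with
$$\tau(a^0,\dots,a^n)=(\s(a^n),a^0,\dots,a^{n-1}).$$
The faces $d_0,\dots,d_{n-1}$ multiply neighbours, $d_n=d_0\tau$, and the
degeneracies insert $1$. On the normalized complex of any paracyclic object,
the Hochschild and Connes operators satisfy \cite{GJ}
\begin{equation}\label{para}
\mathsf B^2=0,\qquad \mathsf b\mathsf B+\mathsf B\mathsf b=1-\tau^{n+1}.
\end{equation}
By definition $HH^\s_*(\A)$ and $HC^\s_*(\A)$ are the Hochschild and cyclic
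homology of the cokernel of $1-\tau^{n+1}$. On total weight $(\mu,\nu)$ the
operator $\tau^{n+1}$ is the scalar $\mu(s)^{-1}\nu(t)$. So this cokernel is
the sum of the weight spaces with $\mu(s)=\nu(t)$.

We need a little homological algebra adapted to (\ref{para}). Let $\zeta$ be a
natural endomorphism of the identity functor of a linear category. A
\emph{$\zeta$-complex} is a cochain complex with an operator $h$ of degree
$-1$ such that $h^2=0$ and $dh+hd=\zeta$. For two of them put
$$\bH^n(X,Y)=H^n\bigl(\Hom^\bullet(X,Y)[[u]],\,[d+uh,-]\bigr).$$

\begin{lemma}\label{unique}
Let $X,X',Y$ be $\zeta$-complexes. If $X$ and $X'$ are homotopy equivalent as
complexes and $H^j\Hom^\bullet(X,X')=0$ for $j<0$, then
$\bH^*(X,Y)\cong\bH^*(X',Y)$ and $\bH^*(Y,X)\cong\bH^*(Y,X')$.
\end{lemma}
\begin{pf}
Let $f_0$ be a homotopy equivalence. Solve $[d,f_j]=-[h,f_{j-1}]$ recursively.
This is possible because the right side is a cocycle of degree $1-2j<0$. Then
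$\sum u^jf_j$ is a cocycle. Composition with it is a quasi-isomorphism modulo
$u$, hence a quasi-isomorphism by completeness.
\end{pf}

\subsection{\sc a paracyclic resolution}

A Yetter--Drinfeld module is a left $\A$-module and right $\A$-comodule with
$$(am)_0\otimes(am)_1=a_2m_0\otimes a_3m_1S^{-1}(a_1).$$
For a comodule $V$, the free module $\A\otimes V$ has a unique such structure
extending the coaction on $1\otimes V$. We denote it by $\A\boxtimes V$.
Morphisms out of it are the same as colinear maps out of $V$, so it is
projective.

Let $I(t)$ be $\A$ with coaction $\Delta$ and action
$$a\cdot m=(gt^{-1})(a_2)\,a_3\,m\,S^{-1}(a_1).$$
Composition with $\varepsilon$ identifies morphisms $Y\to I(t)$ with
functionals $\phi$ on $Y$ such that $\phi(am)=(gt^{-1})(a)\phi(m)$. The
morphism attached to $\phi$ is $m\mapsto\phi(m_0)m_1$. The module $I(t)$ is
the direct sum of the \emph{principal series} modules
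$I(\nu,t)=\bigoplus_{\chi}\A_{\nu,\chi}$. Morphisms into $I(\nu,t)$ correspond
to the functionals supported in weight $\nu$.

The antiautomorphism $\psi(a)=g(a_1)S(a_2)=S^{-1}(a_1)g(a_2)$ satisfies
\begin{equation}\label{psi}
\psi(a_2)a_1=g(a),\qquad \psi(S^{-1}a_1)g(a_2)=a,\qquad (gt^{-1})\circ\psi=t,
\end{equation}
and its double coproduct is $S(a_3)\otimes S(a_2)\otimes\psi(a_1)$. It follows
that
\begin{equation}\label{rot}
V\otimes V'\to\A\boxtimes(V'\otimes V),\qquad
v\otimes v'\mapsto\psi(v'_1)\otimes v'_0\otimes v
\end{equation}
is colinear. Indeed, the coaction sends the image of $v\otimes v'$ to
$$S(v'_3)\otimes v'_0\otimes v_0\otimes\psi(v'_2)v'_1v_1v'_4
=\psi(v'_1)\otimes v'_0\otimes v_0\otimes v_1v'_2 .$$
Taking $V=\bC$ shows that $\vartheta(m)=\psi(m_1)m_0$ is colinear on any
Yetter--Drinfeld module. It is also $\A$-linear, since
$$\vartheta(am)=\psi(S^{-1}a_1)\psi(m_1)\psi(a_3)a_2m_0=a\vartheta(m).$$
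On $I(t)$ we have $\varepsilon\circ\vartheta=t$ by (\ref{psi}). Hence
\begin{equation}\label{twist}
\vartheta=\nu(t)\quad\text{on }I(\nu,t).
\end{equation}

Put $X_n=\A\boxtimes\A^{\otimes(n+1)}$ and
$$\tau(f\otimes a^0\otimes\dots\otimes a^n)=
f\psi(a^n_2)\otimes\s_{s,1}(a^n_1)\otimes a^0\otimes\dots\otimes a^{n-1}.$$
Define faces and degeneracies as before, acting on the factors $a^i$. As
$\s_{s,1}$ is colinear and $\psi$ is antimultiplicative, (\ref{rot}) shows
that this is a paracyclic Yetter--Drinfeld module. Let $X^\mu$ be the part of
its normalized complex where the first weights of the $a^i$ add up to $\mu$.
There $\tau^{n+1}=\mu(s)^{-1}\vartheta$. So $X^\mu$, with $X_n$ in degree $-n$
and $h=\mathsf B$, is a $\zeta$-complex for $\zeta=1-\mu(s)^{-1}\vartheta$.

\begin{prop}\label{ext}
The complex $X^\mu$ is a projective resolution of $I(\mu,s)$. If
$\mu(s)=\nu(t)$, then
$$HH^\s_n(\A)_{\mu,\nu}^*\cong\Ext^n\bigl(I(\mu,s),I(\nu,t)\bigr),\qquad
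HC^\s_n(\A)_{\mu,\nu}^*\cong\bH^n\bigl(X^\mu,I(\nu,t)\bigr).$$
\end{prop}
\begin{pf}
The complex $X_\bullet$ is the Hochschild complex of $\A$ with coefficients in
$\A\otimes\A$, with bimodule structure
$$a\triangleright(f\otimes m)\triangleleft a'=f\psi(a_2)\otimes\s_{s,1}(a_1)ma'.$$
This bimodule is free on $1\otimes1$, because $\psi$, $\s_{s,1}$ and
$a\otimes a'\mapsto a_2\otimes a_1a'$ are bijective. So the higher homology
vanishes, and $a\mapsto[1\otimes a]$ is a bijection from $\A$ onto $H_0$.

The morphism $X_0\to I(s)$, $f\otimes a\mapsto f\cdot a$, kills boundaries, as
one sees by composing with $\varepsilon$ and using (\ref{psi}). It is inverse
to the bijection just found, which proves the first claim.

Finally, $\Hom(X_n,I(t))=(\A^{\otimes(n+1)})^*$, with $I(\nu,t)$ picking out
the second weight $\nu$. Since $(gt^{-1})\circ\psi=t$, the operator $\tau$ of
$X_n$ induces the transpose of the cyclic operator twisted by $\s_{s,t}$.
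\end{pf}

\section{Harish-Chandra bimodules}\label{s3}

\subsection{\sc verma modules}

We label Verma modules by points $p\in T$. Choose $\lambda\in T$ with
$(\lambda q^\rho)^2=p$, and let $M(p)$ have highest weight vector $v_p$ with
$k_\nu v_p=\nu(\lambda)v_p$. Within a coset $pq^{2P}$ we use the square root
$\lambda q^\mu$ for $pq^{2\mu}$. Write $L(p)$ for the simple quotient,
$M(p)^\vee$ for the dual Verma module, and $v_p^*$ for the highest weight
functional.

The module $V\otimes M(p)$ is filtered by the $M(pq^{2\nu})$, with
multiplicities $\dim V_\nu$ and the higher weights at the bottom. The module
$V\otimes M(p)^\vee$ is filtered by the $M(pq^{2\nu})^\vee$ in the opposite
order. Since $V\otimes M(p)$ is free over $U^-$ on $V\otimes v_p$,
\begin{equation}\label{frob}
\Hom_U\bigl(V\otimes M(p),M(p')^\vee\bigr)\cong(V_\mu)^*,\qquad p'=pq^{2\mu},
\end{equation}
by $\phi\mapsto v^*_{p'}\phi(-\otimes v_p)$. In category $\cO$ there are no
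higher extensions from Verma modules to dual Verma modules.

We quote four results. They hold for every $q$ that is not a root of unity,
and over any extension field of $\bC$.

\begin{itemize}
\item[(Q1)] \cite{Jo,VY} For every $U$-module $M$, the braiding and its
inverse are $U$-linear maps $V\otimes M\to M\otimes V$ of the form
$v\otimes m\mapsto l^\pm(v_1)m\otimes v_0$. Here $l^+:\A\to U^{\ge0}$ and
$l^-:\A\to U^{\le0}$ are algebra maps that reverse the coproduct. The Cartan
part of $l^\pm(a)$ is $\varepsilon(a)k_{\pm\nu}$ for $a\in\A_{\mu,\nu}$. The
map $J(a)=l^-(a_2)S(l^+(a_1))$ is a bijection from $\A$ onto the ad-locally
finite part $U^\fin$.
\item[(Q2)] \cite{Jo,VY} The centre of $U$ is $Z\cong\bC[T]^W$, where $z$ acts
on $M(p)$ by $z(p)$.
\item[(Q3)] \cite{DK}, \cite[\S8]{HY} The module $M(p)$ is simple if and only
if $p$ is antidominant.
\item[(Q4)] The map $\phi\mapsto(1\otimes v_\lambda^*)\phi(v_\lambda)$
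identifies $\Hom_U(V(\lambda),V\otimes V(\lambda))$ with
$$V_0[\lambda]=\{v\in V_0: e_i^{\langle\lambda,\al_i^\vee\rangle+1}v=0
\text{ for all }i\}$$
\cite[Ch.~23]{Lu}. The space $V_0$ has a basis, namely the dual canonical
basis, such that each $V_0\cap\ker e_i^n$ is spanned by a subset of it
\cite[\S5]{Ka}.
\end{itemize}

\subsection{\sc principal series}

For a $U$-bimodule $Y$ let $Y^\fin$ be the sum of the type 1
finite-dimensional submodules for the adjoint action. It is a
Yetter--Drinfeld module under
$$a\cdot m=l^-(a_2)\,m\,S(l^+(a_1)).$$
Indeed, the Yetter--Drinfeld condition says that
$v\otimes m\mapsto v_1\cdot m\otimes v_0$ is $U$-linear, and this map is a
composite of the two maps in (Q1).

Let $\cP$ be the category of bimodules $V\otimes U$, with diagonal left action
and right action on $U$. The morphism
$\A\boxtimes V\to(V\otimes U)^\fin=V\otimes U^\fin$ sends $a\otimes v$ to
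$l^-(a_2)v\otimes J(a_1)$, so it is bijective by (Q1). Since
$\Hom(V\otimes U,Y)=\Hom_U(V,Y^\fin)$, the category $\cP$ is equivalent to the
category of the $\A\boxtimes V$. These are finitely generated projective
generators. Thus Yetter--Drinfeld modules are the same as \emph{$\cP$-modules},
by which we mean contravariant linear functors from $\cP$ to vector spaces.
The category $\cP$ is $Z$-linear through the right action.

\begin{lemma}\label{ps}
As a $\cP$-module, $I(\mu,s)$ is the functor
$$X\mapsto\Hom_U\bigl(X\otimes_UM(p),M(p')^\vee\bigr),\qquad
p=sq^{-\mu},\quad p'=sq^\mu.$$
\end{lemma}
\begin{pf}
This functor corresponds to $Y=\Hom_\bC(M(p),M(p')^\vee)^\fin$. Let $\lambda$
and $\lambda q^\mu$ be the two highest weights. By (Q1), the functional
$m\mapsto v_{p'}^*(mv_p)$ on $Y$ transforms under $\A$ by the character
$(\lambda^2q^\mu)^{-1}=gs^{-1}$. It is supported in weight $\mu$, so it defines
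a morphism $Y\to I(\mu,s)$. By (\ref{frob}) this is bijective on every
isotypic component.
\end{pf}

\subsection{\sc deformation}

Fix a coset $\Lambda\subset T$ of $q^{2P}$, with root system $\Phi'$ and Weyl
group $W'$. For $\al\in\Phi'$ we have $s_\al p=pq^{-2n_\al(p)\al}$. The map
$\al\mapsto n_\al(p)(\al,\al)/2$ extends additively to $\bZ\Phi'$. So we can
fix $\pi:\Lambda\to P\otimes\bQ$ with
$$\pi(pq^{2\nu})=\pi(p)+\nu,\qquad
\langle\pi(p),\al^\vee\rangle=n_\al(p)\quad(\al\in\Phi'),$$
and $\pi$ is $W'$-equivariant.

Since $G$ is simply connected, the stabilizer $W_p$ is generated by the
$s_\al$ with $\al(p)=1$ \cite{St}. In particular $W_p\subset W'$. Let
$\xi\in\fh$ be the formal variable of $R$. The map $z\mapsto z(pe^\xi)$
identifies the completion of $Z$ at $p$ with $R^p=R^{W_p}$.

Let $M_R(p)$ be the Verma module over $U\otimes R$ with parameter $pe^\xi$. We
use similar notation for any $R$-algebra, in particular for
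$\bK=\mathrm{Frac}\,R$. Formula (\ref{frob}) holds over all of them. For
$w\in W'$, an element $f\in R^p$ of the completed centre acts on $M_R(wp)$ by
$w(f)$. The modules $M_\bK(p)$ are simple and have distinct central characters.

\begin{lemma}\label{codim}
Let $\fp\subset R$ be a prime of height one with residue field $\Bbbk$. Let
$p\ne p'$ in $\Lambda$ satisfy $p'/p\in q^{2Q}$. If $M_\Bbbk(p)$ and
$M_\Bbbk(p')$ have the same central character, then $\fp=(\al)$ and
$p'=s_\al p$ for some $\al\in\Phi'^+$. If $\al\in\Phi'^+$ and $n_\al(p)>0$,
there is an embedding
\begin{equation}\label{emb}
M_{R/\al}(s_\al p)\hookrightarrow M_{R/\al}(p).
\end{equation}
\end{lemma}
\begin{pf}
Some $w\in W$ satisfies $w(pe^\xi)=p'e^\xi$ modulo $\fp$. Hence $wp=p'$ and
$w\xi=\xi$ modulo $\fp$. So $w=s_\al$ is a reflection and $\fp=(\al)$.

Write $p'=pq^{-2\chi}$ with $\chi\in Q$. Then
$\al(p)^{\langle\nu,\al^\vee\rangle}=q^{2(\nu,\chi)}$ for all $\nu\in P$. This
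forces $\chi=n\al$ with $n\in\bZ$. Taking $\langle\nu,\al^\vee\rangle=1$ gives
$\al(p)=q_\al^{2n}$.

If $n_\al(p)>0$ and $\fp=(\al)$, then $M_\Bbbk(p)$ is reducible by (Q3). By the
first part, its proper singular vectors have the weight of $s_\al p$. Clearing
denominators gives (\ref{emb}).
\end{pf}

The next statement is a form of the separation of variables and determinant
theorems of Joseph and Letzter \cite{Jo}. We give a proof that is valid for
all our $q$.

\begin{prop}\label{prv}
The $Z$-module $\Hom_\cP(V'\otimes U,V\otimes U)$ is free of finite rank, and
for every $p\in T$
$$\Hom_\cP(V'\otimes U,V\otimes U)\otimes_ZR\;\cong\;
\Hom_{U\otimes R}\bigl(V'\otimes M_R(p),V\otimes M_R(p)\bigr).$$
\end{prop}
\begin{pf}
By duality we may take $V'=\bC$. Put $N=(V\otimes U^\fin)^U$ and
$H=\Hom(M_R(p),V\otimes M_R(p))$. Define $\ell:H\to V_0\otimes R$ by
$\ell(\phi)=(1\otimes v_p^*)\phi(v_p)$. It is injective, by (\ref{frob}) and
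because $M_\bK(p)=M_\bK(p)^\vee$. As $v_p^*(J(a)v_p)=(gp^{-1})(a)$, letting $p$
vary gives a $Z$-linear map $\ell:N\to V_0\otimes\bC[T]$.

\emph{A basis of $N$.} The Peter--Weyl decomposition of $\A$ gives
$N=\bigoplus_{\lambda\in P^+}N_\lambda$ with
$N_\lambda\cong\Hom_U(V(\lambda),V\otimes V(\lambda))$. The functions in
$\ell(N_\lambda)$ involve only the characters $\chi(p)^{-1}$ with $\chi$ a
weight of $V(\lambda)$. By (Q4), the coefficient of $\lambda(p)^{-1}$ is an
isomorphism $N_\lambda\to V_0[\lambda]$.

Let $v^j$ be the basis in (Q4), and let $\lambda_j$ be the least dominant
weight with $v^j\in V_0[\lambda_j]$. Let $n^j\in N_{\lambda_j}$ have leading
coefficient $v^j$. Multiply $n^j$ by the orbit sum in $Z$ with leading term
$(\lambda-\lambda_j)(p)^{-1}$. The product lies in
$\bigoplus_{\lambda'\le\lambda}N_{\lambda'}$ and has leading coefficient
$v^j$. By induction on $\lambda$, the $n^j$ generate $N$ over $Z$. The
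determinant $\delta=\det(\ell(n^j))\in\bC[T]$ has a nonzero leading term, so
they form a basis.

Put $m_\al=\sum_{n\ge1}\dim V_{n\al}$. Since $e_i^n:V_0\to V_{n\al_i}$ is
onto, $\sum_j\langle\lambda_j,\al_i^\vee\rangle=m_{\al_i}$. As $m_\al$ is
$W$-invariant, this says that
$\sum_j\lambda_j=\frac12\sum_{\al>0}m_\al\al$. So the Newton polytope of
$\delta$ lies in $\sum_{\al>0}m_\al[-\al/2,\al/2]$. This is a translate of the
Newton polytope of
$$\Pi=\prod_{\al>0}\ \prod_{n\ge1}\bigl(\al(p)-q_\al^{2n}\bigr)^{\dim V_{n\al}}.$$

\emph{A lower bound.} Suppose $n=n_\al(p)>0$ with $\al>0$, and let
$\fp=(\al)$, with residue field $\Bbbk$. By Lemma~\ref{codim}, no higher
weight has the same central character as $M_\Bbbk(p)$. Hence
$\dim\Hom(M_\Bbbk(p),V\otimes M_\Bbbk(p''))$ is the multiplicity of
$M_\Bbbk(p)$ in the Verma filtration of the target. This is $\dim V_0$ for
$p''=p$, and $\dim V_{n\al}$ for $p''=s_\al p$.

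By (\ref{emb}) the second space embeds in the first, and $\ell$ vanishes on
it. So the image of $H$ in $V_0\otimes\Bbbk$ spans a subspace of codimension
at least $\dim V_{n\al}$. Therefore $H_\fp$ has colength at least
$\dim V_{n\al}$ in $V_0\otimes R_\fp$.

\emph{Conclusion.} We have $N\otimes_ZR\subset H\subset V_0\otimes R$ for
every $p$, so $\Pi$ divides $\delta$. Comparing Newton polytopes shows that
$\delta/\Pi$ is a monomial. Thus $N\otimes_ZR_\fp=H_\fp$ for all primes of
height one. Since $N\otimes_ZR$ is free, it equals $H$.
\end{pf}

\section{Resolution of the principal series}\label{s4}

\subsection{\sc blocks and translation bimodules}

From now on $b,c,o$ denote antidominant points of $\Lambda$, and $o$ is a
fixed one with $W_o=1$, so that $R^o=R$. Put $\beta=\pi(b)$, $\gamma=\pi(c)$,
$R_0=R^{W'}$ and $U_c=U\otimes_ZR^c$. By Proposition~\ref{prv},
\begin{equation}\label{bc}
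\Hom(X,Y)\otimes_{R^c}R\cong\Hom\bigl(XM_R(c),YM_R(c)\bigr)
\end{equation}
for direct summands $X,Y$ of bimodules $V\otimes U_c$. Here $XM$ means
$X\otimes_{U_c}M$. These $\Hom$ spaces are free over $R^c$, so identities
between morphisms can be checked over $\bK$.

The module $V\otimes M_\bK(c)$ is a direct sum of modules $M_\bK(p)$. Let
$\pr_b$ be the projection onto those with $p\in W'b$. At a prime of height
one, decompose by central characters and by cosets of $Q$.
Lemma~\ref{codim} then shows that $\pr_b$ is defined over $R_\fp$. Hence it is
defined over $R$.

The projection $\pr_b$ is the left action of an element of $Z\otimes\bK$, and
we may average this element over $W_c$. So $\pr_b\in\End(V\otimes U_c)$. Since
$z(wp\,e^\xi)=w\bigl(z(pe^\xi)\bigr)$, it also acts on $V\otimes M_\bK(wc)$,
for $w\in W'$, as the projection onto the summands in $W'b$.

Let $\cP(b,c)$ be the category of summands of the bimodules
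$\pr_b(V\otimes U_c)$. The idempotent completion of $\cP\otimes_ZR^c$ is the
direct sum of these \emph{blocks} over all $b$. On $\cP(b,c)$ the left action
of $Z$ extends by continuity to $R^b$, so its objects are
$U_b$-$U_c$-bimodules. The left and right actions of $R_0$ agree. Tensor
product maps $\cP(b,c)\times\cP(c,c')$ to $\cP(b,c')$. We use the subscripts
$L$ and $R$ for left and right actions.

\begin{lemma}\label{theta}
On $\cP(b,c)$ we have $\vartheta=\kappa\exp(\beta_L-\gamma_R)$ for a constant
$\kappa\in\bC^\times$.
\end{lemma}
\begin{pf}
Note that $\beta\in R^b$ and $\gamma\in R^c$. Consider a summand $M_\bK(wb)$
of $V\otimes M_\bK(c)$, and put $\mu=w\beta-\gamma$. By (\ref{twist}) and
Lemma~\ref{ps} over $\bK$, $\vartheta$ acts on it by $\mu(cq^\mu)e^\mu$. The
operator $\beta_L-\gamma_R$ acts on it by $\mu$. Finally,
$$\mu(cq^\mu)=\mu(cq^{-2\gamma})\,q^{(\beta,\beta)-(\gamma,\gamma)}.$$
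This does not depend on $w$, because the roots of $\Phi'$ are trivial on
$cq^{-2\gamma}$.
\end{pf}

Define the \emph{translation bimodule} $\Theta_c^b=\pr_b(V\otimes U_c)$, where
$V$ is simple with extremal weight $\beta-\gamma$. As $\beta$ and $\gamma$ are
antidominant, $|w\beta-\gamma|\ge|\beta-\gamma|$ for $w\in W'$, with equality
only if $w\beta\in W_c\beta$. Thus, for $w\in W'$,
\begin{equation}\label{trans}
\Theta_o^cM(wo)=M(wc),\qquad
\Theta_c^oM(wc)\text{ is filtered by the }M(wvo),\ v\in W_c,
\end{equation}
each occurring once. The same holds for dual and for deformed Verma modules.

The evaluation and coevaluation maps of $V$ make $V\otimes U$ and
$V^*\otimes U$ biadjoint. Over $\bK$ they pair the summand leading from $p$ to
$p'$ only with the summand leading from $p'$ to $p$. They therefore restrict
to maps making $\Theta_c^b$ and $\Theta_b^c$ biadjoint.

Let $\al$ be a simple root of $\Phi'$. There is an antidominant $c_\al$ with
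stabilizer $\{1,s_\al\}$. To find it, use a weight $\nu$ with
$\langle\nu,\al^\vee\rangle=1$ to reach the wall of $\al$, then move far along
that wall. Put $\theta_\al=\Theta_{c_\al}^o\Theta_o^{c_\al}$, and let
$$\mathsf F_\al=(U_o\to\theta_\al)$$
be the unit of adjunction, placed in degrees $-1,0$. By (\ref{bc}) we have
$\End(\Theta_o^{c_\al})=R$. So the unit generates $\Hom(U_o,\theta_\al)\cong R$
and the counit generates $\Hom(\theta_\al,U_o)\cong R$. The dual complex
$\mathsf F_\al^*$ is therefore isomorphic to the counit, in degrees $0,1$.

If $ws_\al>w$ in $W'$, then $ws_\al o$ is higher than $wo$, and there are exact
sequences
\begin{equation}\label{wall}
\begin{gathered}
0\to M(ws_\al o)\to\theta_\al M(wo)\to M(wo)\to0,\\
0\to M(wo)^\vee\to\theta_\al M(wo)^\vee\to M(ws_\al o)^\vee\to0 .
\end{gathered}
\end{equation}
These come from (\ref{trans}). The maps involving $M(wo)$ and $M(wo)^\vee$ may
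be taken to be the counit and the unit, since by adjunction the relevant
$\Hom$ spaces are one-dimensional.

\subsection{\sc the resolution}

Define $\mathsf F_x$ as a product along a reduced word, and put
$$\mathsf K=U_o\otimes_RK,\qquad
\mathsf C(x,y)=\Theta_o^b\,\mathsf F_{x^{-1}}\mathsf K\,\mathsf F_y\,\Theta_c^o .$$
This is a bounded complex in $\cP(b,c)$, in degrees $\le0$.

\begin{prop}\label{res}
Let $sq^\mu=xb$ and $sq^{-\mu}=yc$ with $x,y\in W'$. Then $I(\mu,s)$ is a
module over $\cP\otimes_ZR^c$ supported on the block $\cP(b,c)$, and
$\mathsf C(x,y)$ is a projective resolution of it.
\end{prop}
\begin{pf}
The first claim follows from Lemma~\ref{ps} and (\ref{frob}).

By (Q3), $M_R(o)=M_R(o)^\vee$. So for $X'\in\cP(o,o)$, formulas (\ref{bc}) and
(\ref{frob}) show that $\Hom(X',U_o)$ is a free $R$-module whose reduction
modulo $\fm$ is $\Hom(X'M(o),M(o)^\vee)$. Hence
$$\Hom^\bullet(X',\mathsf K)\to\Hom^\bullet(X'M(o),M(o)^\vee)$$
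is a quasi-isomorphism, also for bounded complexes $X'$.

For $X\in\cP(b,c)$, adjunction now gives a quasi-isomorphism, natural in $X$,
$$\Hom^\bullet(X,\mathsf C(x,y))\to
\Hom^\bullet\bigl(\Theta_b^oX\Theta_o^c\,\mathsf F_y^*M(o),\
\mathsf F_{x^{-1}}M(o)^\vee\bigr).$$
By (\ref{wall}) and induction on length, there are quasi-isomorphisms
$$M(yo)\to\mathsf F_y^*M(o),\qquad
\mathsf F_{x^{-1}}M(o)^\vee\to M(xo)^\vee .$$
The terms in the first argument of $\Hom$ are summands of modules with Verma
filtrations. Those in the second are summands of modules with dual Verma
filtrations. There are no higher extensions between these, so the complex has
cohomology only in degree zero. That cohomology is
$$\Hom\bigl(\Theta_b^oX\Theta_o^cM(yo),M(xo)^\vee\bigr)
=\Hom\bigl(XM(yc),M(xb)^\vee\bigr).$$
Now apply Lemma~\ref{ps}.
\end{pf}

\begin{cor}\label{conj}
If $w\in W$ maps $\Phi^+_{sq^\mu}$ into $\Phi^+$, then
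$I(\mu,s)\cong I(w\mu,ws)$.
\end{cor}
\begin{pf}
The element $w$ carries the antidominant points and simple roots for $\Lambda$
to those for $w\Lambda$. The algebras $U_c$, the projections $\pr_b$ and the
translation bimodules are defined by central characters and $W$-orbits of
weights, so they are unchanged. The two modules thus have the same resolution.
\end{pf}

\subsection{\sc comparison with soergel bimodules}

Let $\cO_R$ be the deformed category $\cO$ with weights in $\Lambda$. We use
its usual formal properties, whose proofs are as in \cite{So1,Fi}. For
$N\gg0$ the module $M_R(pq^{2N\rho})$ is projective, since no higher weight
has its central character. Hence $L(p)$ has a projective cover, which is a
summand of some $V\otimes M_R(pq^{2N\rho})$. Morphisms from this cover to a
deformed Verma module form a free $R$-module and commute with base change. The
rank is the multiplicity of $L(p)$.

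Let $\Xi_c$ be the projective cover of $L(c)=M(c)$. It is indecomposable, so
the block projections show that $\Xi_c\otimes\bK$ involves only the
$M_\bK(wc)$ with $w\in W'$. Likewise, all composition factors of $M(wc)$ have
labels in $W'c$. The centre and the scalars give an action on $\Xi_c$ of
$$E_c=R^c\otimes_{R_0}R .$$

We quote the following description of this ring \cite{GHZ,Fi}. The map
$f\otimes f'\mapsto(w(f)f')_{wc}$ identifies $E_c$ with the ring of families
$(f_p)_{p\in W'c}$ in $R$ such that $f_p\equiv f_{s_\al p}$ modulo $\al$ for
all $\al\in\Phi'$.

\begin{lemma}\label{endo}
We have $\Theta_c^o\Xi_c\cong\Xi_o$,
$\Theta_o^c\Xi_o\cong\Xi_c^{\oplus|W_c|}$ and $\End(\Xi_c)=E_c$.
\end{lemma}
\begin{pf}
Put $m_c(w)=[M(wc):L(c)]$, which is the rank of $\Hom(\Xi_c,M_R(wc))$.
Applying $\Hom(\Xi_c,-)$ to the embeddings (\ref{emb}) gives
$m_c(w)\ge m_c(1)=1$.

The module $\Theta_o^cL(wo)$ is the image of a map $M(wc)\to M(wc)^\vee$, so it
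is $L(wc)$ or zero. For $w=1$ it is $L(c)$. For $1\ne w\in W_c$ it is zero,
because $\Theta_o^cM(wo)=M(c)$ is simple and $M(wo)$ already has the factor
$L(o)$. By adjunction, the projective module $\Theta_c^o\Xi_c$ has $L(o)$ as
its only simple quotient, with multiplicity one. So it is $\Xi_o$.

It follows that $m_o(w)=m_c(w)$. Taking $c=c_\al$ gives $m_o(ws_\al)=m_o(w)$.
Hence all these multiplicities equal $1$, and
$\Xi_c\otimes\bK=\bigoplus_{p\in W'c}M_\bK(p)$.

Next, $\Hom(\Theta_o^c\Xi_o,L(c))=\Hom(\Xi_o,\Theta_c^oM(c))$ has dimension
$|W_c|$. So $\Xi_c^{\oplus|W_c|}$ is a summand of $\Theta_o^c\Xi_o$. Both have
length $|W'|$ over $\bK$, so they are isomorphic.

Finally, $f\in\End(\Xi_c)$ is determined by the scalars $f_p\in R$ by which it
acts on $\Hom(\Xi_c,M_R(p))\cong R$. By (\ref{emb}),
$f_p\equiv f_{s_\al p}$ modulo $\al$. So $f\in E_c$.
\end{pf}

Call a tensor product of bimodules $\Theta_o^c$ and $\Theta_c^o$, for varying
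$c$, a \emph{word}. To a word $X\in\cP(b,c)$ attach the $R^b$-$R^c$-bimodule
$B_X$ obtained by replacing each $\Theta_o^c$ by ${}_{R^c}R_R$ and each
$\Theta_c^o$ by ${}_RR_{R^c}$. For example $B_{\theta_\al}=B_\al$.

\begin{prop}\label{soergel}
For words $X,Y\in\cP(b,c)$ there are isomorphisms
$$\Hom(X,Y)\otimes_{R_0}R\;\cong\;\Hom_{R^b\text{-}R^c}(B_X,B_Y)\otimes_{R_0}R$$
compatible with composition and with the actions of $R^b$ and $R^c$. They can
be chosen so that $\mathsf C(x,y)$ corresponds to $C(x,y)$.
\end{prop}
\begin{pf}
Put $\bV X=\Hom(\Xi_b,X\Xi_c)$, an $E_b$-$E_c$-bimodule. By Lemma~\ref{endo},
$X\Xi_c$ is a sum of copies of $\Xi_b$. So $\bV$ takes tensor products of
words to tensor products of bimodules.

The functor $\Theta_c^o$ induces the natural inclusion $E_c\to E_o$, as one
checks over $\bK$ using (\ref{trans}). Hence $\bV\Theta_c^o$ and, by
adjunction, $\bV\Theta_o^c$ are both $E_o$ with the evident actions. Therefore
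$\bV X\cong B_X\otimes_{R_0}R$, and $\bV$ defines the map in the statement.

As $\bV$ respects tensor products, it respects adjunctions. To prove that the
map is bijective we may thus assume $b=c$ and $X=U_c$. It is then a map of
finitely generated modules over the local ring $E_c$. Tensor it with $R$ along
the multiplication $E_c\to R$, and write $M=M_R(c)$. By (\ref{bc}) the source
becomes $\Hom(M,YM)$. By flatness of $R$ over $R^c$, the target becomes
$$\{m\in B_Y\otimes_{R^c}R:\ fm=mf\text{ for all }f\in R^c\}.$$

Now $B_Y\otimes_{R^c}R=\bV Y\otimes_{E_c}\Hom(\Xi_c,M)=\Hom(\Xi_c,YM)$, because
the adjoint of $Y$ takes $\Xi_c$ to a sum of copies of $\Xi_c$. The displayed
condition says that $m:\Xi_c\to YM$ vanishes over $\bK$ on each $M_\bK(p)$
with $p\neq c$. As $YM$ is torsion free, this means that $m$ factors through
the surjection $\Xi_c\to M$.

So the map becomes an isomorphism of free $R$-modules. It follows that
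$\Hom(R^c,B_Y)$ is free over $R^c$. The original map is then a map of free
$E_c$-modules of finite rank, and it is bijective by Nakayama's lemma.

The image of the unit $U_o\to\theta_\al$ generates
$\Hom(R,B_\al)\otimes_{R_0}R$, which is the free $E_o$-module on $\eta_\al$.
Multiplying the identification $\bV\theta_\al\cong B_\al\otimes_{R_0}R$ by a
unit of $E_o$, we make this image equal to $\eta_\al$. This gives the last
claim.
\end{pf}

\section{Twisted Hochschild and cyclic homology of $\A(G_q)$}\label{s5}

\subsection{\sc the operator $h$}

Let $\epsilon_\al:B_\al\to R$ be the multiplication map. Then
$\epsilon_\al\eta_\al=\al$ and $\eta_\al\epsilon_\al=\frac12(\al_L+\al_R)$. So
for $\lambda\in\fh^*$ the operator
$h_{\al,\lambda}=\langle\lambda,\al^\vee\rangle\epsilon_\al$ on $F_\al$
satisfies
\begin{equation}\label{slide}
[d,h_{\al,\lambda}]=\lambda_L-(s_\al\lambda)_R .
\end{equation}
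On $K$, the exterior multiplication $\lambda\wedge$ satisfies
$[d,\lambda\wedge]=\lambda$.

Write $C(x,y)=F_{\delta_1}\cdots F_{\delta_m}\,K\,F_{\delta_{m+1}}\cdots F_{\delta_{m+n}}$.
Label the gaps between the factors by linear forms, starting with $\beta$ on
the far left. Apply $s_\delta$ on crossing $F_\delta$, and subtract
$x\beta-y\gamma$ on crossing $K$. The labels next to $K$ are then $x\beta$ and
$y\gamma$, and the last label is $\gamma$. If $\lambda_j$ is the label to the
left of $F_{\delta_j}$, put
\begin{equation}\label{defh}
h=(x\beta-y\gamma)\wedge\;+\;\sum_{j=1}^{m+n}h_{\delta_j,\lambda_j}.
\end{equation}
Each term acts on its own tensor factor, with the Koszul sign rule.

The terms anticommute and square to zero, and their commutators with $d$
telescope. So $C(x,y)$ is a $(\beta_L-\gamma_R)$-complex of
$R^b$-$R^c$-bimodules. In the situation of (\ref{target}) and (\ref{source}),
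\begin{equation}\label{middle}
x\beta-y\gamma=w\mu,\qquad x'\beta-y'\gamma=\nu .
\end{equation}

\subsection{\sc proof of theorem \ref{main}}

Put $I=I(\mu,s)$ and $I'=I(\nu,t)$, and let $\Lambda$ be the coset of $tq^\nu$.

\emph{Reduction to one block.} By Lemma~\ref{ps}, $Z$ acts on $I$ and $I'$ by
evaluation at $sq^{-\mu}$ and at $c$. If $sq^{-\mu}\notin Wc$, the pairs are
not linked and $\Ext^*(I,I')=0$. Otherwise, Corollary~\ref{conj} lets us
replace $(\mu,s)$ by a conjugate with $sq^{-\mu}\in W'c$. This does not change
$I$ or $\mu(s)$. Since $W_c\subset W'$, the pairs are now linked if and only if
$sq^\mu\in W'b$.

The functor $-\otimes_ZR^c$ is exact, preserves projectives, fixes $I$, and
does not change morphisms into $I'$. We apply it to the resolution $X^\mu$ of
$I$. If the pairs are not linked, $I$ and $I'$ lie in different blocks, so
again $\Ext^*(I,I')=0$. In the unlinked case the Hochschild homology therefore
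vanishes: by Proposition~\ref{ext} if $\mu(s)=\nu(t)$, and by definition if
not. The cyclic homology then vanishes as well.

\emph{The linked case.} Let $X$ be the component of $X^\mu\otimes_ZR^c$ in the
block $\cP(b,c)$. Put $\zeta=\beta_L-\gamma_R$, which acts as zero on $I$ and
$I'$. By (\ref{twist}) and Lemma~\ref{theta}, $\mu(s)=\kappa=\nu(t)$, so
Proposition~\ref{ext} applies.

On $X$ we have $\mathsf b\mathsf B+\mathsf B\mathsf b=1-e^\zeta$. Dividing
$\mathsf B$ by the central unit $(1-e^\zeta)/\zeta$ makes $X$ a
$\zeta$-complex. This unit acts on $I'$ as $-1$, so the groups $\bH^n(X,I')$
are unchanged.

Now extend scalars from $R_0$ to $R$, and denote this by a tilde. The ring $R$
is free of rank $|W'|$ over $R_0$. Write $\mathsf C=\mathsf C(x,y)$ and
$\mathsf C'=\mathsf C(x',y')$. By Proposition~\ref{soergel} we can transport
$h$ to $\tilde{\mathsf C}$ and $\tilde{\mathsf C}'$, which makes them
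$\zeta$-complexes. By Proposition~\ref{res}, $\tilde X$ and
$\tilde{\mathsf C}$ are projective resolutions of the same module $\tilde I$,
so Lemma~\ref{unique} applies to them. The augmentation
$\tilde{\mathsf C}'\to\tilde I'$ is a quasi-isomorphism that commutes with
$h$. Hence
\begin{align*}
\bH^n(X,I')\otimes_{R_0}R&\cong\bH^n(\tilde X,\tilde I')
\cong\bH^n(\tilde{\mathsf C},\tilde I')
\cong\bH^n(\tilde{\mathsf C},\tilde{\mathsf C}')\\
&\cong H^n\bigl(D^\bullet[[u]],[d+uh,-]\bigr)\otimes_{R_0}R .
\end{align*}
The same argument without $u$ gives
$$\Ext^n(I,I')\otimes_{R_0}R\cong H^n(D^\bullet)\otimes_{R_0}R .$$

The complex $D^\bullet$ is bounded and finitely generated over $R_0$. The
ideal $\fm$ acts on it through the factor $K$, and this action is homotopic to
zero. So $H^*(D^\bullet)$ is finite-dimensional, and hence so is each
cohomology group of $D^\bullet[[u]]$. Dividing dimensions by $|W'|$ and using
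Proposition~\ref{ext} completes the proof. \hfill$\Box$

\section{Closed formulas}\label{s6}

We now prove the four parts of Theorem~\ref{closed}. The symbol $\simeq$ means
homotopy equivalence, and $l$ is the length function of $W'$.

By Rouquier \cite{Ro}, the $F_\al$ satisfy the braid relations up to homotopy.
They are invertible, with inverse
$F_\al^*=(B_\al\xrightarrow{\epsilon_\al}R)$ in degrees $0,1$. We also have
\begin{equation}\label{Kcomm}
KF_\al\simeq F_\al K .
\end{equation}
Indeed, $K$ is the tensor product of the cone of $\al$ with the Koszul complex
on the $s_\al$-invariant linear forms. The second factor commutes with
$F_\al$, and $\al_L$ is homotopic to $-\al_R$ by (\ref{slide}).

If $W''$ is a parabolic subgroup of $W'$, then $R^{W''}$ is a power series
ring in $r$ variables, and $K$ is a free resolution of $\bC$ over it.
Therefore
\begin{equation}\label{KK}
\dim H^n\Hom^\bullet_{R^{W''}}(K,K)=\binom rn .
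\end{equation}

\subsection{\sc generic and trivial twists}

For $\al\in\Phi'$ we have $\al(t)=q_\al^{n_\al(tq^\nu)+n_\al(tq^{-\nu})}$. The
hypothesis of part 1 thus gives $n_\al(tq^\nu)=-n_\al(tq^{-\nu})$. So we may
take $x'=y'w_0'$, where $w_0'$ is the longest element of $W'$. For a linked
pair we may likewise take $x=yw_0'$. Then $y'y^{-1}w$ sends $(\mu,s)$ to
$(\nu,t)$. Conversely, conjugate pairs are linked.

Since $l(x^{-1})+l(y)=l(w_0')$, formula (\ref{Kcomm}) gives
$C(x,y)\simeq KF_{w_0'}\simeq C(x',y')$. Conjugation by $F_{w_0'}$ acts on
indecomposable Soergel bimodules by the diagram automorphism defined by $w_0'$
\cite{EH}. In particular
$$F_{w_0'}(R\otimes_{R^c}R)\simeq(R\otimes_{R'}R)F_{w_0'},\qquad R'=w_0'(R^c).$$
Using the adjunction between induction and restriction, and cancelling
$F_{w_0'}$, we get
\begin{align*}
D^\bullet&\simeq\Hom^\bullet_{R^b\text{-}R}\bigl(KF_{w_0'}\otimes_{R^c}R,\,KF_{w_0'}\bigr)\\
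&\simeq\Hom^\bullet_{R^b\text{-}R}(K\otimes_{R'}R,\,K)
=\Hom^\bullet_{R^b\text{-}R'}(K,K).
\end{align*}
A map $R\to R$ that is linear over $R^b$ and $R'$ is linear over the part of
$R$ lying in the field they generate. This is $R^{W''}$ with
$W''=W_b\cap w_0'W_cw_0'$. Now (\ref{KK}) proves part 1.

\subsection{\sc the top degree}

Choose $x,y$ of minimal length. Then $D^n=0$ for $n>r+l(x)+l(y)$, and this
bound is at most $\dim G$. Equality forces $\Phi'=\Phi$, $x=y=w_0$ and
$W_b=W_c=1$.

In that case let $B$ be the degree zero term of $C(x',y')$. The top cohomology
of $D^\bullet$ is a quotient of $\Hom(R,B)$. The maps that factor through some
$\eta_\al$ die in this quotient, and so does $\fm\Hom(R,B)$.

If $x'=y'=1$, then $B=R$ and the quotient is $R/\fm=\bC$. Otherwise
$B=B_\al B'$ for some $\al$. By self-adjointness of $B_\al$, every map
$R\to B_\al B'$ factors through the unit $R\to B_\al B_\al$. This unit is
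$\eta_\al$ followed by $f\otimes f'\mapsto f\otimes1\otimes f'$. So the
quotient is zero.

Thus the top degree receives one dimension from each solution of
$$tq^{\nu}=zq^{-2\rho-2\lambda'},\qquad tq^{-\nu}=zq^{-2\rho-2\lambda''},
\qquad(\mu,s)=w_0(\nu,t),$$
with $z$ central and $\lambda',\lambda''\in P^+$. These equations say that
$s=w_0t$, $t=zq^{-2\rho-\lambda'-\lambda''}$, $\nu=\lambda''-\lambda'$ and
$\mu=w_0\nu$. Counting the decompositions $\lambda=\lambda'+\lambda''$ proves
part 2.

\subsection{\sc cyclic homology}

For $\xi\in\fh$ let $\iota_\xi$ be the contraction operator on the factor $K$.
It anticommutes with $d$. By (\ref{middle}), $[h,\iota_\xi]$ equals
$(w\mu)(\xi)$ on $C(x,y)$ and $\nu(\xi)$ on $C(x',y')$. So if
$(\mu,\nu)\ne(0,0)$, multiplication by $u$ on $D^\bullet[[u]]$ is homotopic to
zero. The long exact sequence of multiplication by $u$ then gives
$$\dim HH^\s_n(\A)_{\mu,\nu}=\dim HC^\s_n(\A)_{\mu,\nu}+\dim HC^\s_{n-1}(\A)_{\mu,\nu}.$$
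This is the first claim of part 3. With part 2, it shows that these weights
contribute nothing to $HC^\s_n(\A)$ for $n\ge\dim G$.

Now let $\mu=\nu=0$. The pairs are linked exactly when $t\in Ws$. In that case
$b=c$, and we choose $x=y$ and $x'=y'$ of minimal length. By part 2 the groups
$HC^\s_n$ are $2$-periodic for $n\ge\dim G$. For large $n$ they are computed by
the $\bZ/2$-graded complex $(D^\bullet,[d+h,-])$, since $D^\bullet$ is bounded.

We use the crossing change of \cite{GH}. Every coefficient
$\langle\lambda_j,\delta_j^\vee\rangle$ in (\ref{defh}) is nonzero, as
otherwise a letter could be deleted from the word for $x$ without changing
$x\gamma$. For $k\ne0$, rescaling the summand $R$ gives an isomorphism of
$\bZ/2$-graded objects
$$(F_\al,\ \eta_\al+k\epsilon_\al)\cong(F_\al^*,\ \epsilon_\al+k\eta_\al).$$
We may therefore replace each factor $F_\al$ to the left of $K$ by $F_\al^*$,
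with homotopy $k\eta_\al$. This turns $C(x,x)$ into a
$(\gamma_L-\gamma_R)$-complex whose underlying complex is
$F_x^{-1}KF_x\simeq K$.

By Lemma~\ref{unique} and (\ref{KK}) we may replace it by $K$ with $h=0$. The
same applies to $C(x',x')$. So for large $n$ the dimension is
$\sum_{j\equiv n\ (2)}\binom rj=2^{r-1}$, which proves part 3.

\subsection{\sc extensions of verma modules}

In part 4 we have $\Phi'=\Phi$, $b=c=q^{-2\rho}$ and $y=y'=1$. Hence
$$D^\bullet=\Hom^\bullet(F_{x^{-1}},F_{x'^{-1}})\otimes_R\End^\bullet_R(K).$$
The first factor is a bounded complex of free right $R$-modules. The second is
quasi-isomorphic to $\bigwedge\fh$, on which $\fm$ acts as zero.

By Soergel \cite{So1,So2}, reduction modulo $\fm$ on the right identifies
morphisms between products of the $B_\al$ with morphisms between the
projective objects of $\cO$ obtained from $\Delta(0)$ by wall-crossing. Under
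this identification $F_{x^{-1}}$ is a projective resolution of
$\Delta(x\cdot0)$, by the exact sequences
$$0\to\Delta(w\cdot0)\to\theta_\al\Delta(w\cdot0)\to\Delta(ws_\al\cdot0)\to0
\qquad(ws_\al>w).$$
Part 4 follows. \hfill$\Box$

\subsection{\sc quantum $SL(2)$}

Let $G=SL(2)$, with fundamental weight $\varpi$. Then $\s_{s,t}$ multiplies the
first two standard generators by $\varpi(t/s)$ and $\varpi(st)^{-1}$. These
are the two parameters of \cite{HK1}.

A linked weight space has Hochschild Poincar\'e polynomial $1+z$ if
$\Phi'=\emptyset$. The same holds if $b$ or $c$ is fixed by $s_\al$, because
$F_\al\simeq R$ after restricting one side to $R^{s_\al}$. In the remaining
cases put $m=l(x)+l(y)-l(x')-l(y')$. Using (\ref{Kcomm}) and
$$F_\al^2\simeq\bigl(R\xrightarrow{\eta_\al}B_\al\xrightarrow{\al_L-\al_R}B_\al\bigr),$$
one finds the following Poincar\'e polynomials.
$$\begin{array}{c|ccccc}
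m&-2&-1&0&1&2\\\hline
&1+z&0&1+z&(1+z)^2&(1+z)(1+z+z^2)
\end{array}$$

For the parameters $(q^{-N},1)$ with $N\ge2$, exactly $N-1$ weights have $m=2$
and none has $m=1$. So $\dim HH_2^\s=2(N-1)$ and $\dim HH_3^\s=N-1$, in
agreement with the corrected values in \cite{HK2}. For the parameters
$(q^{-N},q^{\pm M})$ with $M,N>0$, two weights have $m=1$. They give the
dimensions $2,4,2$ found in \cite{HK1}.

\section{Conclusions}

For automorphisms coming from $T\times T$, the twisted Hochschild and cyclic
homology of $\A(G_q)$ is governed by the integral Weyl group $W'$ and two of
its parabolic subgroups. The parameter $q$ only decides which of these data
occur. Nothing is lost by working over $\bC$: in characteristic zero the
complexes are defined over a finitely generated field, and homology commutes
with field extension. The Nakayama automorphism of $\A$ is $S^2$ composed with
a winding automorphism \cite{BZ}, so it is one of the $\s_{s,t}$. By
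Poincar\'e duality, Theorem~\ref{main} therefore also determines the
Hochschild cohomology of $\A$.

We have not treated roots of unity, or automorphisms outside $T\times T$ such
as those induced by symmetries of the Dynkin diagram. For roots of unity, the
results of \cite{Vu} suggest that Rouquier complexes for the affine Weyl group
should appear.

\end{document}
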